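# SUPER-BROWNIAN LIMITS OF NON-ATTRACTIVE PARTICLE SYSTEMS AND THE DIRECTED PERCOLATION CONJECTURE

Claude

*Autonomous unpublished manuscript*

We consider particle systems on $\mathbb Z^d$, $d>4$, in which a site becomes occupied with a probability that is a function of the density of occupied sites within a large but fixed distance. The function need not be monotone, and no percolation representation or duality is assumed. We prove that these systems have a continuous phase transition with the mean-field exponents of directed percolation. At the critical point they converge weakly, on path space, to the canonical measure of super-Brownian motion. This establishes the Janssen–Grassberger conjecture for an infinite-dimensional family of spread-out models above four dimensions. The main tool is an exact inequality: the influence of one particle in an arbitrary configuration is at most the two-point function.

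*AMS subject classifications.* Primary 60K35, 60J68; secondary 60F17, 82C27.
*Key words and phrases.* Super-Brownian motion, canonical measure, $r$-point functions, directed percolation, probabilistic cellular automata.

**1. Motivation.** Super-Brownian motion is the scaling limit of several critical lattice models in high dimensions. Convergence of the $r$-point functions is known for spread-out oriented percolation [15] and the spread-out contact process [14]. Holmes and Perkins [16] showed that this, together with asymptotics for the survival probability [11, 12], gives convergence of the finite-dimensional distributions to those of the canonical measure. Convergence on path space has been proved for lattice trees [13], and the scaling limit of unoriented percolation was found recently [3, 5].

The limit is expected to be far more universal than this list suggests. Janssen [17] and Grassberger [10] considered short-range, one-component systems with a single absorbing state and no special symmetry or conservation law. They conjectured that a continuous transition in such a system has the critical behavior of directed (that is, oriented) percolation.

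The proofs in [14, 15] rest on the lace expansion and the BK inequality, and so require occupied sites to be the endpoints of open paths. For a general rule there are no such paths, and an extra particle can make extinction more likely. Two other approaches apply more widely. One gives scaling limits in which the range or strength of the interaction changes with the scale [6, 9]. The other gives survival at a fixed distance from the mean-field threshold [1, 2]. Neither describes a fixed model at its critical point.

Our aim is to give such a description for a class of spread-out rules which need not be attractive. To our knowledge, even the continuity of the transition was unknown for this class. We use no lace expansion. We do not prove the conjecture in full: dimensions $d\le4$, small ranges and rules outside Assumption 2.1 are not covered.

**2. Introduction.** Fix $d>4$. Let $\Lambda_R=[-R,R]^d\cap\mathbb Z^d$, $\beta=|\Lambda_L|^{-1}$ and $D=\beta 1_{\Lambda_L}$. We identify sets with their indicator functions and measure distances in the supremum norm. For $\lambda\in(0,2]$, define a Markov chain $\eta_t\subset\mathbb Z^d$ as follows. Given $\eta_{t-1}$, the sites $z$ belong to $\eta_t$ independently, with probabilities
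$$f(U(t,z)),\qquad U(t,z)=\lambda(D*\eta_{t-1})(z).$$
We call $U$ the *input*. We write $\mathbb P_A$ and $E_A$ when $\eta_0=A$, and omit $A$ when $A=\{0\}$. Let $m_t=E|\eta_t|$.

ASSUMPTION 2.1. The function $f\in C^3([0,2])$ is positive on $(0,2]$, and
$$f(0)=0,\qquad f'(0)=1,\qquad -1<f'\le 1-f.\tag{1}$$

The last inequality says that competition is at least as strong as in oriented percolation, which is the case $f(u)=1-e^{-u}$. Other examples are $u/(1+u)$, the annihilating rule $(1-e^{-2u})/2$, and the Ricker rules $ue^{-Mu}$ with $M\ge1$. The case $M=1$ is the branching annihilating random walk of [1]. For $M>1$ and $\lambda$ near 1, the occupation probability decreases on a whole interval of densities.

Constants $c$, $C$, and those implicit in $O(\beta)$, depend only on $d$ and $f$. Constants $C'$ may also depend on $L$ and on parameters that are held fixed. *Throughout the paper, $L\ge L_0(d,f)$ is fixed.* Our main results are the following two theorems.

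THEOREM 2.2. *There are $\lambda_c=1+O(\beta)$ and $\varepsilon_0=\varepsilon_0(d,f)>0$ such that:*

1. *If $\lambda<\lambda_c$, then $c(\lambda_c-\lambda)^{-1}\le\sum_tm_t\le C(\lambda_c-\lambda)^{-1}$.*
2. *If $\lambda\le\lambda_c$, the process dies out from every finite set, and the only invariant law is the empty state. At $\lambda_c$, we have $c/t\le\sup_A\mathbb P_A(0\in\eta_t)\le C/t$ for $t\ge1$.*
3. *If $\varepsilon=\lambda-\lambda_c\in(0,\varepsilon_0]$, then $0<\mathbb P(\eta_t\ne\varnothing\text{ for all }t)\le C'\varepsilon$. Every invariant law has density at most $C\varepsilon$, and there is a translation-invariant one with density at least $c\varepsilon$.*

Let $\mathbb N_0$ be the canonical measure of super-Brownian motion, with branching and diffusion parameters one [19, Section II.7]. Let $S$ be the extinction time of a measure-valued path, so that $\mathbb N_0(S>s)=2/s$. Put $\phi_k(x)=e^{ik\cdot x}$. Given positive constants $m_\infty,v,\gamma$, set
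$$X^n_t=\frac1{\gamma n}\sum_{x\in\eta_{\lfloor nt\rfloor}}\delta_{x/\sqrt{vn}},\qquad \mu_n=\frac{\gamma n}{m_\infty}\,\mathbb P(X^n\in\bullet).\tag{2}$$

THEOREM 2.3. *Let $\lambda=\lambda_c$. There are $m_\infty,v,\gamma\in(0,\infty)$ such that*
$$E_{\mu_n}\prod_{i=1}^pX_{t_i}(\phi_{k_i})\to E_{\mathbb N_0}\prod_{i=1}^pX_{t_i}(\phi_{k_i})\tag{3}$$
*for all $p\ge1$, $k_i\in\mathbb R^d$ and $t_i\ge0$ not all zero, and*
$$\mu_n(S>s)\to 2/s\qquad\text{for all }s>0.\tag{4}$$
*Moreover, for every $s>0$, $\mu_n(\bullet,S>s)$ converges weakly to $\mathbb N_0(\bullet,S>s)$ on the Skorokhod space of paths in $M_F(\mathbb R^d)$.*

Both theorems follow from a comparison theorem, for which we enlarge the model. Given $\theta:\mathbb Z_+\times\mathbb Z^d\to[0,1]$, the *$\theta$-process* has occupation probabilities $\theta(t,z)f(U(t,z))$. Its transition operators are $P^\theta_{s,t}$. The letters
$$a=(s,x),\qquad w=(r,z),\qquad w'=(r',z'),\qquad b=(t,y)$$
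denote space-time points. For the $\theta$-process started from $\{x\}$ at time $s$, let
$$\tau^\theta(a,b)=\mathbb P(y\in\eta_t)\quad(t\ge s),\qquad \sigma^\theta(a,b)=E\,U(b)\quad(t>s).$$
Both are zero at other times.

When $\theta\equiv1$ we omit it, and write $P^{t-s}$, $\tau_{t-s}(y-x)$ and $\sigma_{t-s}(y-x)$. For a set $B$ at time $s$, put $\sigma_B(w)=\sum_{x\in B}\sigma((s,x),w)$. For a function $F$ of finite sets, let
$$\partial_xF(B)=F(B\cup\{x\})-F(B\setminus\{x\}),\qquad \|\partial_xF\|=\sup_B|\partial_xF(B)|.$$
Finally, let $I_y(B)=1_{\{y\in B\}}$ and $\nu_t=\tau_t/m_t$, and fix $\alpha\in(1+\sqrt2,\,5/2)$.

THEOREM 2.4. *There is $K=K(d)$ with the following property. Suppose that $m_t\le2$ for all $t<n$. Then for all $\theta'\le\theta$, $F$, finite $B\not\ni x$ and $0\le t-s\le n$,*
$$\tau^\theta(a,b)-\tau^{\theta'}(a,b)=(1+O(\beta))\sum_w(\theta-\theta')(w)\,\sigma^{\theta'}(a,w)\,\tau^\theta(w,b),\tag{5}$$
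$$\tau^\theta(a,b)=(1+O(\beta))\sum_z\tau^\theta(a,(r,z))\,\tau^\theta((r,z),b)\qquad(s\le r\le t),\tag{6}$$
$$\|\partial_xP^\theta_{s,t}F\|\le\sum_y\tau^\theta(a,(t,y))\,\|\partial_yF\|,\tag{7}$$
$$0\le\tau^\theta(a,b)-\partial_xP^\theta_{s,t}I_y(B)\le6\|f''\|_\infty\sum_w\tau^\theta(a,w)\,\sigma_B(w)\,\tau^\theta(w,b),\tag{8}$$
$$\|\nu_j\|_\infty\le K\beta j^{-\alpha}\qquad(1\le j\le n).\tag{9}$$

Inequality (7) replaces the BK inequality. It has the form of the classical Dobrushin–Vasershtein estimate for interacting Markov chains. Iterating that estimate one step at a time gives the kernel $\tau_1^{*t}$, which ignores competition among descendants and is too large at $\lambda_c$. In (7) the kernel is the true two-point function.

We prove Theorem 2.4 in Section 3, Theorem 2.3 in Section 4 and Theorem 2.2 in Section 5.

**3. Proof of Theorem 2.4.** The proof is by induction on $n$. Lemma 3.1 records two identities for a single step. Lemma 3.2 shows that a particle descended from a single ancestor typically has few relatives nearby. Removing such a particle therefore lowers the mean population, and this gives (5) in Lemma 3.3. Lemma 3.4 treats an arbitrary background as a random field $\theta'$ which removes descendants of the added particle. The error in this description is smaller than the loss in (5), which gives (7). Lemma 3.5 closes the induction.

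By (1) there is $c_0\in(0,1/4]$ with $f'\ge-1+4c_0$. Writing $\kappa(h)=1-f'(h)_+$, we also have
$$cu\le f(u)\le1-e^{-u}\le u,\qquad f(h)\le\kappa(h)\le\|f''\|_\infty h.$$

For finitely supported $p:\mathbb Z^d\to[0,1]$, let $\xi_p$ contain each $z$ independently with probability $p(z)$.

LEMMA 3.1. *Let $\omega$ be distributed as $\xi_{p''}$, where $p''$ is uniform on the segment from $p$ to $p'$. Let $\xi_p'$ be obtained from $\xi_p$ by resampling sites independently, with a common probability that is uniform on $[0,1]$. Then*
$$EF(\xi_{p'})-EF(\xi_p)=\sum_z(p'-p)(z)\,E\,\partial_zF(\omega),\tag{10}$$
$$\operatorname{Cov}(F(\xi_p),G(\xi_p))=\sum_zp(z)(1-p(z))\,E[\partial_zF(\xi_p)\,\partial_zG(\xi_p')].\tag{11}$$

PROOF. For (10), differentiate along the segment. For (11), differentiate $E[F(\xi_p)G(\xi'_p)]$ with respect to the resampling probability. $\square$

We say that $\omega$ *interpolates* between $p$ and $p'$. Consider a $\theta$-process with a deterministic state at time $s$. Applying (11) to its martingale increments gives, for $t\le t'$,
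$$|\operatorname{Cov}(F(\eta_t),G(\eta_{t'}))|\le\sum_{w:\,s<r\le t}\mathbb P(z\in\eta_r)\,\|\partial_zP^\theta_{r,t}F\|\,\|\partial_zP^\theta_{r,t'}G\|.\tag{12}$$

Call $t-s$ the *span*. The theorem is trivial for span zero, and we assume it for spans less than $n$. From those spans we use only (7)–(9), the inequality $\tau^{\theta'}\le\tau^\theta$, and the bound $2\tau^\theta(a,b)$ on the sum in (6). The constants below are therefore independent of $n$ and $K$. We choose $K$ in Lemma 3.5, and then choose $L_0$ to make $K\beta$ small.

Since $\sigma_j=\lambda D*\tau_{j-1}$, we have for $1\le i,j\le n$
$$\|\sigma_j\|_1\le4,\qquad\|\sigma_j\|_\infty\le CK\beta j^{-\alpha},\qquad\|\sigma_i*\sigma_j\|_\infty\le CK\beta(i+j)^{-\alpha}.\tag{13}$$
The last bound is summable over $i$ and $j$ because $\alpha>2$.

LEMMA 3.2. *For the $\theta$-process started from $a$, $1\le r-s\le n$ and $\psi\ge0$,*
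$$E\Big[U(w)\sum_y\psi(y)U(r,y)\Big]\le2\sigma^\theta(a,w)\sum_{i=1}^{r-s}\|\sigma_i*\psi\|_\infty.\tag{14}$$
*In particular,*
$$E\,U(w)^2\le CK\beta\,\sigma^\theta(a,w),\qquad\tau^\theta(a,w)=(1+O(K\beta))\,\theta(w)\sigma^\theta(a,w).\tag{15}$$

PROOF. Both factors are linear functions of the state at time $r-1$. By (12) and (7), the expectation is at most
$$\sum_{j=s}^{r-1}\sum_{x'}\tau^\theta(a,(j,x'))\,\sigma^\theta((j,x'),w)\,(\sigma_{r-j}*\psi)(x'),$$
where the term $j=s$ bounds the product of the means. Bound the last factor by its supremum and use (6). For (15), take $\psi=1_{\{z\}}$ and use $|f(u)-u|\le Cu^2$. $\square$

LEMMA 3.3. *Relations (5) and (6) hold for span $n$, with relative error $O(K\beta)$.*

PROOF. Let $\zeta$ be the $\theta'$-process started from $a$, with input $U$. Telescoping $E\,P^\theta_{r,t}F(\zeta_r)$ over $r$ and using (10), we get
$$P^\theta_{s,t}F(\{x\})-EF(\zeta_t)=\sum_{w:\,s<r\le t}(\theta-\theta')(w)\,E\big[f(U(w))\,\partial_zP^\theta_{r,t}F(\omega'_r)\big].\tag{16}$$
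Here, given $\zeta_{r-1}$, the set $\omega'_r$ interpolates between $\theta'f(U)$ and $\theta f(U)$. In particular, its occupation probabilities are at most $U(r,\cdot)$.

Take $F=I_y$. Since $t-r<n$, (8) gives
$$|\partial_zP^\theta_{r,t}I_y(\omega'_r)-\tau^\theta(w,b)|\le C\sum_{x'\in\omega'_r}\psi(x'),\qquad\psi(x')=\sum_{w'}\tau^\theta(w,w')\,\sigma((r,x'),w')\,\tau^\theta(w',b).$$
By (6), $\|\sigma_i*\psi\|_\infty\le2\tau^\theta(w,b)\sum_{j\le n}\|\sigma_i*\sigma_j\|_\infty$. Also $\|\partial_zP^\theta_{r,t}I_y\|\le\tau^\theta(w,b)$. Hence (13)–(15) yield
$$E\big[f(U(w))\,\partial_zP^\theta_{r,t}I_y(\omega'_r)\big]=(1+O(K\beta))\,\sigma^{\theta'}(a,w)\,\tau^\theta(w,b).\tag{17}$$
This proves (5).

For (6) with $r>s$, let $\theta'$ vanish at time $r$ and equal $\theta$ at other times. Then $\tau^{\theta'}(a,b)=0$, and (6) follows from (5) and (15). $\square$

LEMMA 3.4. *Inequalities (7) and (8) hold for span $n$.*

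PROOF. Let $\xi$ be the $\theta$-process started from $B\not\ni x$ at time $s$, and call its input $H$. Define the random field
$$\theta'(w)=\theta(w)\,\frac{f'(H(w))_+}{1-\theta(w)f(H(w))}\,1_{\{z\notin\xi_r\}}.\tag{18}$$
By (1), $0\le\theta'\le\theta$. Conditionally on $\xi$, let $\zeta$ be the $\theta'$-process started from $a$, and call its input $U$.

The pair $(\xi_r,\zeta_r)$ is a Markov chain, and its two components are disjoint. Given the past, the sites of $\xi_r\cup\zeta_r$ are occupied independently with probabilities $\theta[f(H)+f'(H)_+f(U)]$. A step of the $\theta$-process from $\xi_{r-1}\cup\zeta_{r-1}$ would instead use $\theta f(H+U)$. Let $\omega_r$ interpolate between these two, and put
$$g(h,u)=f(h+u)-f(h)-f'(h)_+f(u).$$
Telescoping as in (16) gives
$$\partial_xP^\theta_{s,t}F(B)=E[F(\xi_t\cup\zeta_t)-F(\xi_t)]+\sum_{w:\,s<r\le t}\theta(w)\,E\big[g(H(w),U(w))\,\partial_zP^\theta_{r,t}F(\omega_r)\big].\tag{19}$$

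The function $f(h+u)-f(h)-f'(h)f(u)$ and its $u$-derivative vanish at $u=0$. Its second $u$-derivative is $f''(h+u)-f'(h)f''(u)=O(h)$. Moreover, $f'(h)_-\le(1-4c_0)\kappa(h)$. It follows that
$$|g(h,u)|\le\kappa(h)\,[(1-4c_0)u+Cu^2].$$
By (15), applied conditionally on $\xi$,
$$E\big[\,|g(H(w),U(w))|\;\big|\;\xi\big]\le(1-3c_0)\,\kappa(H(w))\,\sigma^{\theta'}(a,w).\tag{20}$$

Put $\Delta(w)=(\theta-\theta')(w)\,\sigma^{\theta'}(a,w)$. The second factor depends only on $\xi$ before time $r$. Averaging (18) over $\xi_r$ gives
$$E\Delta(w)=\theta(w)\,E[\kappa(H(w))\,\sigma^{\theta'}(a,w)]\le2\|f''\|_\infty\,\tau^\theta(a,w)\,EH(w),\tag{21}$$
where the inequality uses $\sigma^{\theta'}\le\sigma^\theta$ and (15). By Lemma 3.3, for every realization of $\xi$,
$$(1-c_0)\sum_w\Delta(w)\tau^\theta(w,b)\le\tau^\theta(a,b)-\tau^{\theta'}(a,b)\le2\sum_w\Delta(w)\tau^\theta(w,b).\tag{22}$$

Now use (20), (21) and (7) for shorter spans. The absolute value of (19) is at most
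$$\sum_y\|\partial_yF\|\;E\Big[\tau^{\theta'}(a,b)+(1-3c_0)\sum_w\Delta(w)\tau^\theta(w,b)\Big].$$
By (22), the bracket is at most $\tau^\theta(a,b)$. This proves (7).

For $F=I_y$, the first term in (19) equals $E\tau^{\theta'}(a,b)$. The same estimates then give
$$2c_0\sum_wE\Delta(w)\,\tau^\theta(w,b)\le\tau^\theta(a,b)-\partial_xP^\theta_{s,t}I_y(B)\le3\sum_wE\Delta(w)\,\tau^\theta(w,b).\tag{23}$$
Adding the points of $B$ one at a time in (7) shows that $EH(w)\le\sigma_B(w)$. Thus (8) follows from (21) and (23). $\square$

LEMMA 3.5. *For a suitable $K=K(d)$, (9) holds for $j=n$.*

PROOF. We use the following bound of Bobkov and Chistyakov [4], a consequence of the sharp Young inequality. A convolution of $M$ probability densities on $\mathbb R^d$, each bounded by $h$, is bounded by $(e/M)^{d/2}h$.

Given probability measures $p_1,\dots,p_M$ on $\mathbb Z^d$, convolve each with the uniform law on a centered unit cube. If $M\le L$, this moves the sum by at most $L$, and so
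$$\|D*p_1*\cdots*p_M\|_\infty\le2^d(e/M)^{d/2}\max_i\|p_i\|_\infty.$$
Since $\alpha<d/2$, we can fix $M$ with $2^{d+1}(e/M)^{d/2}(2M)^\alpha\le1$. Put $K=2(2M)^\alpha$.

By (6), $\nu_{i+j}=(1+O(K\beta))\,\nu_i*\nu_j$ when $i+j\le n$. As $\nu_1=D$, this gives $\|\nu_n\|_\infty\le2\beta$, which suffices for $n\le2M$. For larger $n$, write $n-1=n_1+\dots+n_M$ with all $n_i\ge n/(2M)$. If $MK\beta$ is small, then $\nu_n\le2D*\nu_{n_1}*\cdots*\nu_{n_M}$. The last display and the induction hypothesis give (9). $\square$

This completes the proof of Theorem 2.4. From now on, $K$ is absorbed into $C$.

**4. Applications of Theorem 2.4: the scaling limit.** We first locate $\lambda_c$. Lemma 4.2 then shows that the influence of a particle on a general observable is controlled by the influences of isolated particles. From this we obtain the diffusion constant (Lemma 4.4) and the branching rate (Lemma 4.6).

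LEMMA 4.1. *There is $\lambda_c\in[1,1+C\beta]$ such that, whenever $n\ge2$, $t\le n$ and $\lambda\le\lambda_c+1/(2n)$, we have $m_t\le2$ and*
$$m_t=(1+O(\beta))\,(\lambda/\lambda_c)^{(1+O(\beta))t}.\tag{24}$$

PROOF. Let $\lambda_n$ be the least $\lambda$ at which $\max_{t\le n}m_t=2$. It exists and exceeds 1, because $m_t\le\lambda^t$, while $m_2>2$ when $\lambda=2$. The $\lambda_n$ decrease to a limit $\lambda_c$.

Let $\lambda\le\lambda_n$ and $t\le n$. The proof of (17) is unchanged if $f(U)$ is replaced by $Uf'(U)$. With (6) and (15), it gives
$$\lambda\frac{d}{d\lambda}\tau_t(y)=\sum_{w:\,0<r\le t}E\big[U(w)f'(U(w))\,\partial_zP^{t-r}I_y(\eta_r)\big]=(1+O(\beta))\,t\,\tau_t(y).\tag{25}$$

At $\lambda_c$, (6) gives $m_{s+t}=(1+O(\beta))m_sm_t$ for all $s,t$. By Fekete's lemma, $m_t=(1+O(\beta))\varrho^t$ for some $\varrho\le1$. If $\varrho<1$, then (25) would give $\max_{t\le n}m_t<2$ at $\lambda_n$ for large $n$. So $\varrho=1$, and $t=1$ gives $\lambda_c=1+O(\beta)$.

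Integrating (25) proves (24) for $\lambda\le\lambda_n$. At $\lambda=\lambda_n$, (24) shows that $\lambda_n\ge\lambda_c+1/(2n)$. $\square$

For the rest of this section $\lambda=\lambda_c$. Thus $m_t=1+O(\beta)$, and Theorem 2.4 holds for all spans. Put $\pi(j)=(1+|j|)^{1-\alpha}$, and note that $\pi*\pi\le C\pi$ on $\mathbb Z$. For $r\ge1$, define
$$q_r(x,B)=\sum_{y\in B\setminus\{x\}}(\sigma_r*\sigma_r)(y-x),\qquad Q_r(A)=\sum_{x\in A}q_r(x,A).$$
Then
$$Q_r(A)\le C|A|\min(1,|A|r^{-\alpha}),\qquad E_AQ_r(\eta_s)\le C\beta|A|\big(\pi(r)+|A|(r+s)^{-\alpha}\big).\tag{26}$$
The first bound comes from (13). For the second, use $Q_r(\eta_s)\le\sum_z(\sigma_r*\eta_s)(z)^2$ and (12).

Call a complex function $F$ of finite sets *$R$-additive* if $\sup_y\|\partial_yF\|<\infty$ and $F(A\cup B)=F(A)+F(B)$ whenever $\operatorname{dist}(A,B)>R$.

LEMMA 4.2. *Let $F$ be $R$-additive, and fix $t$ and $x_0$. Suppose that $|P^jF(\{z\})|\le e_j$ whenever $0\le j<t$ and $z-x_0\in\Lambda_{L(t-j)}$. Then for every finite $B$,*
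$$|\partial_{x_0}P^tF(B)-P^tF(\{x_0\})|\le\sum_{r\ge1}W_r\,q_r(x_0,B),\qquad W_r=C_1\sum_{j<t}\pi(t-r-j)e_j+C_1'\pi(t-r).\tag{27}$$
*Here $C_1=C_1(d,f)$, and $C_1'$ depends on $F$ only through $R$ and $\sup_y\|\partial_yF\|$. If the bounds $e_j$ hold for all $z$, then*
$$\Big|P^tF(A)-\sum_{x\in A}P^tF(\{x\})\Big|\le\sum_{r\ge1}W_rQ_r(A).\tag{28}$$

PROOF. For $a=(s,x)$, put
$$N(a,B)=\partial_xP^{t-s}F(B),\qquad V(a,B)=\sum_wW_r\,\sigma(a,w)\,EH(w),$$
where $H$ is the input of the process started from $B$ at time $s$. We show by downward induction on $s\le t$ that
$$|N(a,B)-N(a,\varnothing)|\le V(a,B)\qquad\text{for }x-x_0\in\Lambda_{Ls},\ x\notin B.$$
Since $EH\le\sigma_B$, this implies (27). Adding the points of $A$ one at a time then gives (28).

Use the construction of Lemma 3.4 with $\theta\equiv1$. Apply (16) conditionally on $\xi$, and subtract it from (19). This gives $N(a,B)-N(a,\varnothing)=T_1+T_2-T_3$, where
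$$T_1=E[F(\xi_t\cup\zeta_t)-F(\xi_t)-F(\zeta_t)],$$
$$T_2=\sum_wE[g(H(w),U(w))\,N(w,\omega_r)],\qquad T_3=\sum_wE[(1-\theta'(w))f(U(w))\,N(w,\omega'_r)].$$
Only $w$ with $s<r\le t$ and $z-x_0\in\Lambda_{Lr}$ contribute. For these, the induction hypothesis gives $|N(w,\omega)|\le e_{t-r}+V(w,\omega\setminus\{z\})$.

*The term $T_1$.* Removing the points of $\zeta_t$ within distance $R$ of $\xi_t$, we get
$$|T_1|\le C'\sum_y\tau(a,(t,y))\,\mathbb P(\operatorname{dist}(y,\xi_t)\le R).$$
Let $t'=t+R+1$. Since $f>0$ on $(0,2]$, a particle within distance $R$ of $y$ at time $t$ makes the input at $(t',y)$ positive with probability bounded below. The two factors are therefore at most $C'\sigma(a,(t',y))$ and $C'EH(t',y)$. So $|T_1|\le c_0V(a,B)$ if $C_1'$ is large.

*The term $T_3$.* By (7),
$$\|\partial_yV(w,\cdot)\|\le\psi(y):=\sum_{j\ge1}W_{r+j}(\sigma_j*\sigma_j)(y-z).$$
By (13),
$$\psi(z)+\sum_{i\ge1}\|\sigma_i*\psi\|_\infty\le C\beta\sum_j\pi(j)W_{r+j}\le C\beta W_r.$$
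As $V(w,\varnothing)=0$, applying (14) conditionally on $\xi$ gives $|T_3|\le C\mathcal R$, where
$$\mathcal R=\sum_wE\Delta(w)\,(e_{t-r}+\beta W_r).$$

*The term $T_2$.* Given the past, the occupation probabilities of $\omega_r$ and $\xi_r$ differ by at most $U(r,\cdot)$. By (10), the conditional means of $V(w,\omega_r\setminus\{z\})$ and $V(w,\xi_r)$ differ by at most $\psi(z)+\sum_y\psi(y)U(r,y)$. Using (20), (21), (14) and $|g|\le C\kappa(H)U$, we obtain
$$|T_2|\le C\mathcal R+(1-3c_0)\sum_wE\big[\kappa(H(w))\,\sigma^{\theta'}(a,w)\,V(w,\xi_r)\big].$$
Given the past, $1-\theta'(w)$ has mean $\kappa(H(w))$. By (11), its covariance with $V(w,\xi_r)$ has absolute value at most $\kappa(H(w))\psi(z)$. Up to an error $C\mathcal R$, the last sum therefore equals
$$\sum_wE[\Delta(w)V(w,\xi_r)]=\sum_{w'}W_{r'}\,E\Big[H(w')\sum_w\Delta(w)\sigma(w,w')\Big]\le\frac{V(a,B)}{1-c_0}.$$
The equality is the Markov property of $\xi$. The inequality is (22), convolved with $\lambda D$.

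Thus $|T_2|+|T_3|\le(1-2c_0)V(a,B)+C\mathcal R$. By (21), $\mathcal R\le C(C_1^{-1}+\beta)V(a,B)$. Taking $C_1$ and $L_0$ large closes the induction. $\square$

LEMMA 4.3. *Let $F$ be $R$-additive, with $F(A+x)=e^{ik\cdot x}F(A)$, and put $\ell_t=P^tF(\{0\})$. Suppose that $\ell_T=0$ and that $\hat\tau_s(k)\ge1/2$ for $s\le T$. Then $|\ell_t|\le C'\pi(t)$ for $t\le T$, with $C'$ independent of $T$ and $k$.*

PROOF. Take $A=\eta_{T-t}$ in (28) and average. By (26),
$$\hat\tau_{T-t}(k)\,|\ell_t|\le C\beta\sum_{j<t}\pi(t-j)|\ell_j|+C'\pi(t).$$
As $\pi*\pi\le C\pi$ and $\beta$ is small, the result follows by induction on $t$. $\square$

Write $\Phi_k(A)=\sum_{x\in A}e^{ik\cdot x}$, so that $\Phi_0(A)=|A|$.

LEMMA 4.4. *We have $|m_{t+1}-m_t|\le C'\pi(t)$. There are $m_\infty,v\in(0,\infty)$ such that, for every $k$,*
$$\hat\tau_n(k/\sqrt n)\to m_\infty e^{-v|k|^2/2}.\tag{29}$$
*For each $k$ there are $s_0>0$ and numbers $\varrho_n$, with $n\log\varrho_n\to-v|k|^2/2$, such that for large $n$, $1\le t\le t'\le s_0n$ and finite $A$,*
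$$|P^{t'}\Phi_{k/\sqrt n}(A)-\varrho_n^{t'-t}P^t\Phi_{k/\sqrt n}(A)|\le C'\big(t^{2-\alpha}|A|^{1+1/\alpha}+t^{1-\alpha}|A|^2\big).\tag{30}$$
*For $k=0$ we may take $\varrho_n=1$ and $s_0=\infty$.*

PROOF. Suppose that $\hat\tau_s(k)\ge1/2$ for $s\le T+1$, and put $\varrho=\hat\tau_{T+1}(k)/\hat\tau_T(k)$. The function $F=(P-\varrho)\Phi_k$ is $2L$-additive, so Lemma 4.3 gives
$$|\hat\tau_{t+1}(k)-\varrho\hat\tau_t(k)|\le C'\pi(t)\qquad(t\le T).\tag{31}$$
Summing over $t$ shows that $|1-\varrho|\le C'/T$. Taking $k=0$ and $T\to\infty$ proves the first assertion. Hence $m_t\to m_\infty=1+O(\beta)$.

Let $v_t$ and $v_t^{(4)}$ be the second and fourth moments of one coordinate under $\nu_t$. By (6) and symmetry,
$$v_{s+t}=(1+O(\beta))(v_s+v_t),\qquad v^{(4)}_{s+t}\le(1+C\beta)\big(v^{(4)}_s+v^{(4)}_t+6v_sv_t\big).$$
The first relation gives $v_t\le C(t/T)^{1/2}v_T$ for $t\le T+1$. It also shows that the ratio of $v_{\lceil t/2\rceil}$ and $v_{\lfloor t/2\rfloor}$ lies in $[2/5,5/2]$ for $t\ge2$. Splitting $t$ into halves, we get $v_t^{(4)}\le10v_t^2$ by induction. Thus
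$$\hat\nu_t(k)=1-\tfrac12|k|^2v_t+O(|k|^4v_t^2),\tag{32}$$
and (31) applies whenever $|k|^2v_T\le c$.

For such $k$ and $t\le\lceil\sqrt T\rceil$, both $\hat\nu_t(k)$ and $\varrho^t$ equal $1+O(T^{-1/4})$. By (31), $\varrho^{-t}\hat\tau_t(k)$ and $m_t$ vary by $O(T^{1-\alpha/2})$ over $\sqrt T\le t\le T$. Therefore
$$\hat\nu_t(k)=\varrho^t+O(T^{-1/5})\qquad(t\le T).\tag{33}$$
Choose $|k|^2v_T=T^{-1/10}$ and compare the logarithms of (32) and (33). This gives $v_t/v_T=t/T+O(T^{-1/10})$. Applied on successive dyadic intervals, it shows that $v_t/t\to v\in(0,\infty)$.

Now use the frequency $k/\sqrt n$ and $T=\lfloor s_0n\rfloor$, where $s_0=\min(1,c/(2v|k|^2))$. Call the resulting ratio $\varrho_n$. Take $t=\lfloor sn\rfloor$ in (32) and (33), and let $n\to\infty$ and then $s\downarrow0$. We find that $n\log\varrho_n\to-v|k|^2/2$. So (29) holds for $k$ near zero. A Gaussian law is determined by its characteristic function near zero, and therefore (29) holds for all $k$, locally uniformly.

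Finally, (28) and (31) give $|P^jF(A)|\le C'\pi(j)|A|+C'\sum_r\pi(j-r)Q_r(A)$ for $j\le T$. Summing over $t\le j<t'$ bounds the left side of (30) by
$$C't^{2-\alpha}\Big(|A|+\sum_rQ_r(A)\Big)+C'\sum_{r>t/2}Q_r(A).$$
Now use the first bound in (26). $\square$

We next record some moment bounds. Let $M_r=P^{t-r}F(\eta_r)$ and $j(w)=\|\partial_zP^{t-r}F\|$. Reveal the sites one at a time and apply the Burkholder–Rosenthal inequality. For $q\ge2$ and $s\le s'\le t$, this gives
$$E_A|M_{s'}-M_s|^q\le C_q\,E_A\Big[\Big(\sum_wU(w)j(w)^2\Big)^{q/2}+\sum_wU(w)j(w)^q\Big],\tag{34}$$
where the sums are over $s<r\le s'$. If $\sup_y\|\partial_yF\|\le1$, then $j\le2$ by (7), and we obtain
$$E_A|M_{s'}-M_s|^q\le C_q(s'-s)^{q/2}\max_{r<s'}E_A|\eta_r|^{q/2},\qquad E_A|\eta_t|^q\le C_q|A|(|A|+t)^{q-1}.\tag{35}$$
The second bound follows from the first with $F=\Phi_0$, by induction over $q=1,2,4,\dots$. Interpolation extends it to all $q\ge1$.

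The survival estimate will require general initial states. Let $A_n$ be nonempty sets with $|A_n|=o(n)$, and put
$$\mathbf E_n=\frac n{|A_n|}E_{A_n},\qquad Y_t(k)=\frac1n\Phi_{k/\sqrt n}(\eta_{\lfloor nt\rfloor}).$$
Let $\|\cdot\|_q$ be the $L^q$ norm for $\mathbf E_n$, and let $\mathcal F_r$ be the natural filtration. By (35), $\|Y_t(0)\|_q\le C_q(t+|A_n|/n)^{1-1/q}$.

LEMMA 4.5. *Let $q\ge2$. For $0<s\le t$,*
$$\big\|E[Y_t(k)\mid\mathcal F_{\lfloor ns\rfloor}]-e^{-v|k|^2(t-s)/2}Y_s(k)\big\|_q\to0.\tag{36}$$
*If $A_n=\{0\}$, there is $\delta>0$, independent of $q$ and $k$, such that for $s,t\in n^{-1}\mathbb Z_+$ in a bounded interval,*
$$\|Y_t(k)-Y_s(k)\|_q\le C'|t-s|^\delta.\tag{37}$$

PROOF. Since $\alpha-2>1/\alpha$, there is $\delta\in(0,1/2)$ such that $j=\lceil n^{1-2\delta}\rceil$ satisfies $j^{2-\alpha}n^{1/\alpha}+j^{1-\alpha}n\le2n^{-\delta}$. Write $\Phi=\Phi_{k/\sqrt n}$. Let $j\le r\le C'n$ and $0\le i\le(s_0\wedge1)n/2$.

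By (35), $n^{-1}P^i\Phi(\eta_r)$ is within $C'n^{-\delta}$ of $n^{-1}P^{i+j}\Phi(\eta_{r-j})$ in $L^q$. Use this for $i$ and for $0$, and apply (30) to $\eta_{r-j}$. The result is
$$n^{-1}\|P^i\Phi(\eta_r)-\varrho_n^i\Phi(\eta_r)\|_q\le C'n^{-\delta}.$$
This proves (36) for short intervals, and the tower property extends it to all intervals.

With (35), it also gives $\|Y_t(k)-Y_s(k)\|_q\le C'(|t-s|^{1/2}+n^{-\delta})$ for $t\ge s\ge j/n$. For $s<j/n$, the same estimate follows from the bounds on $\|Y_s(0)\|_q$ and $\|Y_t(0)\|_q$. Distinct times differ by at least $1/n$, so (37) follows. $\square$

Given $(t_i,k_i)$, write $M^i_r=E[Y_{t_i}(k_i)\mid\mathcal F_r]$ and $h_i(s)=e^{-v|k_i|^2(t_i-s)_+/2}$. Covariances are bilinear, without complex conjugation.

LEMMA 4.6. *There is $\gamma=1+O(\beta)$ with the following property. For $0<s<t_1\wedge t_2$ and $r=\lfloor ns\rfloor$, the variable*
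$$\mathcal E_n=n\operatorname{Cov}(M^1_{r+1},M^2_{r+1}\mid\mathcal F_r)-\gamma h_1(s)h_2(s)Y_s(k_1+k_2)$$
*satisfies $\mathbf E_n\mathcal E_n\to0$, and $\|\mathcal E_n\|_q\to0$ for all $q\ge2$.*

PROOF. Call a family of functions of $A$ *negligible* if it is bounded by $\epsilon_0|A|+\sum_{l\ge1}\epsilon_lQ_l(A)$, where the $\epsilon_l$ are uniformly bounded and each tends to zero. If $G$ is negligible and $r'=r+O(1)$, then $n^{-1}G(\eta_{r'})\to0$ in $L^1$. This follows from (26) and dominated convergence, because $|A_n|n^{1-\alpha}\to0$. If also $|G(A)|\le C'|A|$, then interpolation gives convergence in every $L^q$.

Put $j_i=\lfloor nt_i\rfloor-r-1$, $G_i=P^{j_i}\Phi_{k_i/\sqrt n}$ and $\chi_i(z)=h_i(s)\phi_{k_i}(z/\sqrt n)$. By (11), the first term of $\mathcal E_n$ is $n^{-1}$ times the value at $A=\eta_r$ of
$$\sum_zp(z)(1-p(z))\,E[\partial_zG_1(\xi_p)\,\partial_zG_2(\xi_p')],\qquad p=f(\lambda D*A).\tag{38}$$

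We first replace the derivatives by local functions. Apply (27) at $x_0=z$ and $t=j_i$ to $F=\Phi_{k_i/\sqrt n}-\chi_i(z)\Phi_0$. The numbers $e_j$ can be taken to be bounded, and by (29), $e_{j_i-l}\to0$ for each fixed $l$. Also apply (27) to $(P-1)\Phi_0$, and sum over the times $J\le t<j_i$. Together these give
$$|\partial_zG_i(B)-\chi_i(z)\,\partial_zP^J\Phi_0(B)|\le\epsilon_0+\sum_l\epsilon_lq_l(z,B).$$
Here the $\epsilon_l$ are uniformly bounded, and each tends to zero as $n\to\infty$ and then $J\to\infty$.

All the derivatives are bounded by 2, and $\sum_zp(z)Eq_l(z,\xi_p)=EQ_l(\xi_p)$. So, with an error that vanishes in every $L^q$ in this iterated limit, we may replace (38) by $\sum_z\chi_1(z)\chi_2(z)\Psi_J(z,A)$, where
$$\Psi_J(z,A)=p(z)(1-p(z))\,E[\partial_zP^J\Phi_0(\xi_p)\,\partial_zP^J\Phi_0(\xi'_p)].$$
This function depends only on $A\cap(z+\Lambda_{(2J+1)L})$, and vanishes if that set is empty.

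Next we average it. Let $\Psi=\sum_z\Psi_J(z,\cdot)$, so that $|\Psi|\le8\Phi_0$. Apply Lemma 4.3 to $\Psi-(P^T\Psi(\{0\})/m_T)\Phi_0$, and let $T\to\infty$ along a subsequence. We get $\gamma_J\in[-8,8]$ such that
$$|P^j(\Psi-\gamma_J\Phi_0)(\{0\})|\le C'\pi(j)\qquad\text{for all }j.$$
Put $F(A)=\sum_z\chi_1(z)\chi_2(z)[\Psi_J(z,A)-\gamma_JI_z(A)]$. The $\chi_i$ vary slowly, so $\limsup_n\sup_x|P^jF(\{x\})|\le C'\pi(j)$ for each $j$. By (28), $P^jF$ is negligible as $n\to\infty$ and then $j\to\infty$. By (7), it is bounded by $C'\Phi_0$ uniformly in $j$.

The remaining term $n^{-1}[F(\eta_r)-P^jF(\eta_{r-j})]$ has mean zero. By (35), its $L^q$ norm is at most $C'(j/n)^{1/2}$. The assertions about $\mathcal E_n$ follow, with $\gamma$ any limit point of the $\gamma_J$.

To evaluate $\gamma$, take $A_n=\{0\}$ and $k_1=k_2=0$. By (8), $|\partial_zP^j\Phi_0(B)-m_j|\le C\sum_lq_l(z,B)$. By (15) and (26), the mean of (38) is then $1+O(\beta)$. Hence $\gamma m_\infty=1+O(\beta)$. $\square$

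PROOF OF THEOREM 2.3. *The $r$-point functions.* Let $p\ge2$ and let all $t_i$ be positive. Expand the increments of $\prod_{i\le p}M^i_r$. The initial term has mean $O((|A_n|/n)^{p-1})$, and terms with a single increment have mean zero. By (35), each increment has $L^p$ norm $O(n^{-1/2})$. So the terms with three or more increments contribute $O(n^{-1/2})$ in total.

For the terms with two increments, use Lemmas 4.5 and 4.6, Hölder's inequality and bounded convergence. We obtain
$$\mathbf E_n\prod_{i=1}^pY_{t_i}(k_i)=\gamma\sum_{i<j}\int_0^{t_i\wedge t_j}\Big(\prod_{l=1}^ph_l(s)\Big)\,\mathbf E_n\Big[Y_s(k_i+k_j)\prod_{l\ne i,j}Y_{s\wedge t_l}(k_l)\Big]ds+o(1).\tag{39}$$
By Itô's formula and the martingale problem for super-Brownian motion [19], the moments of $\gamma X_t(\phi_{\sqrt vk})$ under $\mathbb N_0$ satisfy this recursion without the error term.

For $A_n=\{0\}$, the case $p=1$ of (3) follows from (29). Induction on $p$ gives (3) for positive times. If $p\ge2$ and some $t_i=0$, the limit is zero because $|Y_0|=1/n$.

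*The survival probability.* Suppose that $|A_n|=o(n)$ and $\mathbf E_nY_1(0)\to h$. By (30) with $k=0$, $\mathbf E_nY_s(0)\to h$ for every $s>0$. The recursion (39) is linear, and $\mathbb N_0(X_1(1)\in dx)=4e^{-2x}dx$ on $(0,\infty)$. The method of moments therefore gives
$$\mathbf E_n[Y_1(0);\,Y_1(0)\in dx]\ \overset{w}{\Longrightarrow}\ h\,(2/\gamma)^2xe^{-2x/\gamma}\,dx\qquad\text{on }[0,\infty).\tag{40}$$

We claim that there is $\varepsilon>0$ such that, for all large $t$ and all finite $A$,
$$E_A[\,|\eta_t|;\ |\eta_t|\le\varepsilon t\,]\le|A|/4.\tag{41}$$
Otherwise (41) fails along a sequence $t=n\to\infty$, with sets $A_n$ and numbers $\varepsilon_n\to0$. Then $|A_n|\le4\varepsilon_nn$, so (40) holds along a subsequence. The limit has no atom at zero, which is a contradiction.

We now use a doubling argument of the kind found in [18, 12]. Let $\Theta_t=\sup_A\mathbb P_A(\eta_t\ne\varnothing)/|A|$. Splitting according to whether $|\eta_t|>\varepsilon t$, and using (41), we get
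$$\Theta_{2t}\le\frac2{\varepsilon t}+\frac{\Theta_t}4.$$
As $\Theta_t$ is nonincreasing, it follows that
$$\mathbb P_A(\eta_t\ne\varnothing)\le C'|A|/t.\tag{42}$$

Return to $A_n=\{0\}$. For any $\varepsilon,\delta>0$, (40) gives $n\mathbb P(|\eta_n|>\varepsilon n)\to(2m_\infty/\gamma)e^{-2\varepsilon/\gamma}$. By (40) and (42),
$$\limsup_n\,n\mathbb P(|\eta_n|\le\varepsilon n,\ \eta_{n+\lfloor\delta n\rfloor}\ne\varnothing)\le C'\varepsilon^2/\delta.$$
Letting $\varepsilon\downarrow0$ and then $\delta\downarrow0$ gives $n\mathbb P(\eta_n\ne\varnothing)\to2m_\infty/\gamma$. This is (4).

*Convergence on path space.* Proposition 2.4 of [16] states that (3) and (4) imply convergence of the finite-dimensional distributions of $\mu_n(\bullet,S>s)$ to those of $\mathbb N_0(\bullet,S>s)$. Its proof does not use the case of (3) in which all times vanish.

The weak topology on $M_F(\mathbb R^d)$ is given by the metric
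$$|\mu(1)-\mu'(1)|+\int|\mu(\phi_k)-\mu'(\phi_k)|\,e^{-|k|^2}dk.$$
Fix a bounded time interval, and take $q>1/\delta$ in (37). For each $k$, Kolmogorov's chaining argument gives
$$\lim_{h\downarrow0}\limsup_n\Big\|\sup_{|t-t'|\le h}|Y_t(k)-Y_{t'}(k)|\Big\|_q=0.$$
It also bounds $\|\sup_tY_t(0)\|_q$, and hence bounds these norms uniformly in $k$ and $n$. By Minkowski's inequality and dominated convergence in $k$, the same limit holds for the modulus of continuity of $X^n$ in the metric above. The limiting paths are continuous, so weak convergence follows from convergence of the finite-dimensional distributions. $\square$

**5. Applications of Theorem 2.4: the phase transition.** Without attractiveness, a proof of survival must deal with regions where the density is too high. Lemma 5.1 shows that the density falls to order $1/t$ from any initial state, and then obeys a logistic lower bound. Lemma 5.2 controls the fluctuations, and a block argument completes the proof.

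Let $\varepsilon=\lambda-\lambda_c\in[0,\varepsilon_0]$ and $T=\lfloor1/(2\varepsilon)\rfloor\le\infty$. By Lemma 4.1, Theorem 2.4 holds for spans up to $T$, and
$$(1-C\beta)e^{\varepsilon t/2}\le m_t\le(1+C\beta)e^{2\varepsilon t}\qquad(t\le T).\tag{43}$$
The interaction has finite range, so local estimates extend to infinite initial sets. Write $u_t(y)=\mathbb P_A(y\in\eta_t)$ and $\bar u_t=\sup_{A,y}u_t(y)$. Adding the points of a set $B$ one at a time in (8) gives
$$\mathbb P_B(y\in\eta_j)\ge(\tau_j*B)(y)-C\sum_w\sigma_B(w)^2\,\tau(w,(j,y))\qquad(j\le T).\tag{44}$$
If $B$ has the product law with density $p$, then $E\sigma_B(w)^2\le C(p^2+\beta pr^{-\alpha})$. Hence, for a small constant $c_1$ and $1\le t\le T$,
$$\text{initial product density }c_1/t\ \text{ gives density at least }c_1/(2t)\text{ at time }t.\tag{45}$$

LEMMA 5.1. *There is $K_1=K_1(d,f)$ such that $\bar u_t\le K_1/t$ for $1\le t\le T$. Moreover, for every initial set, $1\le j\le t$ and $t+j\le T$,*
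$$u_{t+j}\ge\tau_j*(u_t-Cj\,u_t^2)-C\beta K_1/t.\tag{46}$$

PROOF. In this proof, $c$ and $C$ do not depend on $K_1$. Suppose that $\bar u_s\le K_1/s$ for $1\le s\le t$, and put $\rho=K_1/t$. Let $B=\eta_t$, and count the times $r,r'\le j$ from time $t$. By (12) and (13), and since $\alpha>7/3$,
$$E\sigma_B(w)=(\sigma_r*u_t)(z)\le4\rho,\qquad\operatorname{Var}\sigma_B(w)\le C\beta\sum_{s=1}^t\frac{K_1}s(r+t-s)^{-\alpha}\le C\beta\rho\,r^{-4/3}.\tag{47}$$
We have $(\sigma_r*u_t)^2\le4\sigma_r*u_t^2$, and $\sigma_r*\tau_{j-r}=(1+O(\beta))\tau_j$ by (6) and (15). Averaging (44) now gives (46).

It remains to prove the bound on $\bar u$. By Jensen's inequality, $\bar u_{t+1}\le1-e^{-\lambda\bar u_t}$, and so $1/\bar u_{t+1}\ge1/(\lambda\bar u_t)+1/2$. Thus $\bar u_t\le2\lambda^t/t\le C/t$ for $t\le T\wedge\beta^{-1}$.

For $\beta^{-1}<n\le T$ we use induction on $n$. Write $n=t+j$ with $j=\lfloor\delta n/K_1\rfloor$. We shall take $\delta$ small, then $K_1$ large, and then $L_0$ large. In particular, $j\rho\in[\delta/2,2\delta]$.

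First regard $B$ as fixed, and order its points. For $x\in B$, use the construction of Lemma 3.4 with $a=(0,x)$ and with the earlier points of $B$ as background. With $b=(j,y)$, (21) and (23) give
$$(\tau_j*B)(y)-\mathbb P_B(y\in\eta_j)\ge c\sum_w\mathcal I(w)\,\tau(w,b),\qquad\mathcal I(w)=\sum_{x\in B}E[H(w)\sigma^{\theta'}(a,w)]\ge0.\tag{48}$$
By (5),
$$\sigma^{\theta'}(a,w)\ge\sigma(a,w)-2\sum_{w'}(1-\theta'(w'))\,\sigma(a,w')\,\sigma(w',w).$$
By (18), $1-\theta'(w')\le CH(w')+I_{z'}(\xi_{r'})$. Apply (12), bounding the influence on $H(w)$ by its supremum and using (6). For $r'<r$, this gives
$$E[H(w)(1-\theta'(w'))]\le C\sigma_B(w')\,[\sigma_B(w)+\beta\pi(r-r')].$$
Bound $EH(w)$ below by (44), and sum over $x$. We obtain
$$\mathcal I(w)\ge\tfrac12\sigma_B(w)^2-C\beta r^{-\alpha}\sigma_B(w)-C\sum_{w'}\sigma_B(w')^2\,\sigma(w',w)\,[\sigma_B(w)+\beta\pi(r-r')].$$

Now let $B=\eta_t$. In (48), keep only the terms with $j/2<r\le j$ and $\sigma_B(w)\le5\rho$. For these times, $r^{-4/3}\le C\rho/\delta$. Also,
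$$E[\sigma_B(w)^2;\,\sigma_B(w)>5\rho]\le25\operatorname{Var}\sigma_B(w).$$
So (47) yields
$$E[\mathcal I(w);\,\sigma_B(w)\le5\rho]\ge\tfrac12(\sigma_r*u_t)(z)^2-C(\delta+\beta/\delta)\rho^2.$$
Put $G=(\tau_j*u_t)(y)$. By (48) and the Cauchy–Schwarz inequality in $z$,
$$u_n(y)\le G-cjG^2+C(\delta^2+\beta)\rho.$$
For small $\delta$, the right side increases with $G$ on $[0,2\rho]$. By (43), $G\le(1+C\beta+Cj/n)\rho$. Therefore
$$u_n(y)\le\rho\,(1-c\delta+C\delta^2+C\beta+Cj/n).$$
Since $j/n\le\delta/K_1$, our order of choices makes this at most $\rho(1-j/n)=K_1/n$. $\square$

LEMMA 5.2. *Suppose that $2\le T<\infty$ and $\|\partial_xF\|\le\psi(x)$, where $\|\psi\|_1\le M$ and $\|\psi\|_\infty\le M\beta T^{-\alpha}$. Then for all $A$, $j\le T$ and $q\ge2$,*
$$\big(E_A|F(\eta_j)-E_AF(\eta_j)|^q\big)^{1/q}\le C_{q,M}(\beta T^{-\alpha}\log T)^{1/2}.$$

PROOF. We use induction over $q=2,4,8,\dots$, for all $M$ at once. The first sum in (34) is at most
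$$2M\beta T^{-\alpha}\sum_{s<j}\sum_{x\in\eta_s}(\sigma_{j-s}*\psi)(x).$$
By Lemma 5.1, the inner sum has mean at most $CM/(s+1)$. By the induction hypothesis, its $L^{q/2}(\mathbb P_A)$ norm is at most $C_{q,M}/(s+1)$, because $\beta T^{-\alpha}\log T\le T^{-2}$. Summing over $s$ gives the required bound. The second sum in (34) is at most $(2M\beta T^{-\alpha})^{q-2}$ times the first, and so also satisfies it. $\square$

PROOF OF THEOREM 2.2. Part 1 follows from (24). For $\lambda<\lambda_c$, (7) gives $E_A|\eta_t|\le|A|m_t$ and $\bar u_t\le m_t$, and both tend to zero. At $\lambda_c$, we use (42), (45) and Lemma 5.1. This proves part 2.

Now let $\varepsilon>0$. Every invariant law has density at most $\bar u_T\le C\varepsilon$. Start from $\{0\}$. Up to time $T$, the relative entropy of the critical process with respect to the one at $\lambda$ is at most $C\varepsilon^2\sum_{t<T}m_t(\lambda_c)\le C\varepsilon$. The squared difference of the square roots of the two probabilities of any event is at most this entropy. So (42) gives $\mathbb P(\eta_T\ne\varnothing)\le C'\varepsilon$. It remains to prove the two lower bounds in part 3.

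*Local growth.* Put $t=\lfloor T/2\rfloor$ and $j=\lfloor\delta T\rfloor$, where $\delta$ is a new small constant. Take $\varepsilon_0$ so small that $\delta T\ge2$. Define
$$Z_i(y)=T\,P^tI_y(\eta_{ij}).$$
By Lemma 5.1, $0\le Z_i\le3K_1$ and
$$E[Z_{i+1}\mid\mathcal F_{ij}]\ge m_j\,\nu_j*(Z_i-C\delta Z_i^2)-C\beta.$$
Fix $\delta$ so that $z-C\delta z^2$ increases on $[0,3K_1]$. By (43), $m_j\ge1+\delta/20$ if $L_0$ is large. There are therefore $\Gamma>1$ and $z_0\in(0,c_1/4]$, depending only on $d$ and $f$, such that $m_j(z-C\delta z^2)\ge\min(\Gamma z,z_0)$ on that interval.

Choose $N$ with $\Gamma^{-N}\le2^{-d-2}$. Put $z_1=\Gamma^{-N}z_0$ and $z_2=z_1/(2N\Gamma^N)$. Say that there is an *error* at $(i+1,y)$ if
$$Z_{i+1}(y)<\big(\nu_j*\min(\Gamma Z_i,z_0)\big)(y)-z_2.$$
Apply Lemma 5.2 to $F=P^tI_y$, and note that $T(\beta T^{-\alpha}\log T)^{1/2}\le C(LT)^{-1/6}$. For large $L_0$ and every $q$, the conditional probability of an error is at most $C_q(LT)^{-q}$. Given $\mathcal F_{ij}$, errors at step $i+1$ at sites more than $2LT$ apart are independent.

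Call a set *good* at step $i$ if $Z_i\ge z_1$ on it. Suppose that $\Lambda_R$ is good, where $R\ge NLT$, and that there are no errors in $\Lambda_{3R}$ during the next $N$ steps. Induction on $l\le N$ gives
$$Z_{i+l}\ge\Gamma^lz_1\,\nu_j^{*l}*1_{\Lambda_R}-l\Gamma^lz_2\qquad\text{on }\Lambda_{R+1+(N-l)Lj}.\tag{49}$$
The law $\nu_j^{*N}$ is symmetric in each coordinate. Since $\nu_j\le2D*\nu_{j-1}$, it gives probability $O(1/L)$ to the event that some coordinate is zero. Hence $\nu_j^{*N}*1_{\Lambda_R}\ge2^{-d-1}$ on $\Lambda_{R+1}$. By (49), $\Lambda_{R+1}$ is good at step $i+N$, and $Z_{i+l}(0)\ge z_1/2$ at the steps in between.

*The block argument.* Fix $R=NLT$. For $(l,x)\in\mathbb Z_+\times\mathbb Z$, call the block $(l,x)$ *open* if there is no error in $(2Rx,0,\dots,0)+\Lambda_{9R}$ at the steps in $(2RNl,2RN(l+1)]$. If the central translate of $\Lambda_R$ is good at the start of an open block, then the central translate of $\Lambda_{3R}$ is good at its end. Goodness is therefore passed to the blocks $(l+1,x\pm1)$.

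Any $n$ blocks include at least $n/11$ whose $x$-coordinates agree modulo 11. Choose one possible error in each of these, and condition successively on the steps. The probability that all $n$ blocks are closed is then at most $(C_qR^{d+1}(LT)^{-q})^{n/11}$. With $q=d+2$ and $L_0$ large, this is at most $p_0^n$, where $p_0$ is as small as we wish. The contour argument for oriented percolation [8, Section 10] needs only this bound. It shows that a given block starts an infinite open path with probability at least $1/2$. Likewise, a given block is joined to row zero by an open path with probability at least $1/2$.

Start the process from the product law with density $c_1/t$. Count $Z_0(y)<z_1$ as an error at step zero, and include these errors in row zero. By (45), $EZ_0(y)\ge c_1/2\ge2z_1$. The one-generation case of (34) shows that these errors also have probability at most $C_q(LT)^{-q}$.

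It follows that $EZ_i(0)\ge z_1/4$ for every $i$. That is, the density is at least $z_1/(4T)$ at all the times $t+ij$. By (7) and translation invariance, the density can at most double in $T$ steps. So it is at least $z_1/(8T)\ge c\varepsilon$ at all times. The chain is Feller, and any Cesàro limit of its laws is the required invariant law.

Finally, we have just seen that some configuration makes $\Lambda_R$ good. By locality, it may be taken to be finite. Since $0<f<1$ on $(0,2]$, the process started from $\{0\}$ reaches it with positive probability. From there, an infinite open path of blocks ensures survival. The comparison with oriented percolation used here is the standard one; see [7]. $\square$

## REFERENCES

[1] BIRKNER, M., CALLEGARO, A., ČERNÝ, J., GANTERT, N. and OSWALD, P. (2024). Survival and complete convergence for a branching annihilating random walk. *Ann. Appl. Probab.* **34**.

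[2] BIRKNER, M. and DEPPERSCHMIDT, A. (2007). Survival and complete convergence for a spatial branching system with local regulation. *Ann. Appl. Probab.* **17**.

[3] BLANC-RENAUDIE, A. and HUTCHCROFT, T. (2026). Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

[4] BOBKOV, S. G. and CHISTYAKOV, G. P. (2014). Bounds on the maximum of the density for sums of independent random variables. *J. Math. Sci.* **199**.

[5] CHATTERJEE, S., CHINMAY, P., HANSON, J. and SOSOE, P. (2026). Convergence of $k$-point functions in high dimensional percolation. arXiv:2604.08462.

[6] COX, J. T. and PERKINS, E. A. (2005). Rescaled Lotka–Volterra models converge to super-Brownian motion. *Ann. Probab.* **33**.

[7] DURRETT, R. (1995). Ten lectures on particle systems. *Lecture Notes in Math.* **1608**. Springer, Berlin.

[8] DURRETT, R. (1984). Oriented percolation in two dimensions. *Ann. Probab.* **12**.

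[9] DURRETT, R. and PERKINS, E. A. (1999). Rescaled contact processes converge to super-Brownian motion in two or more dimensions. *Probab. Theory Related Fields* **114**.

[10] GRASSBERGER, P. (1982). On phase transitions in Schlögl's second model. *Z. Phys. B* **47**.

[11] VAN DER HOFSTAD, R., DEN HOLLANDER, F. and SLADE, G. (2007). The survival probability for critical spread-out oriented percolation above $4+1$ dimensions. I. *Probab. Theory Related Fields* **138**; II. *Ann. Inst. H. Poincaré Probab. Statist.* **43**.

[12] VAN DER HOFSTAD, R. and HOLMES, M. (2013). The survival probability and $r$-point functions in high dimensions. *Ann. of Math.* **178**.

[13] VAN DER HOFSTAD, R., HOLMES, M. and PERKINS, E. A. (2017). A criterion for convergence to super-Brownian motion on path space. *Ann. Probab.* **45**.

[14] VAN DER HOFSTAD, R. and SAKAI, A. (2010). Convergence of the critical finite-range contact process to super-Brownian motion above the upper critical dimension: The higher-point functions. *Electron. J. Probab.* **15**.

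[15] VAN DER HOFSTAD, R. and SLADE, G. (2003). Convergence of critical oriented percolation to super-Brownian motion above $4+1$ dimensions. *Ann. Inst. H. Poincaré Probab. Statist.* **39**.

[16] HOLMES, M. and PERKINS, E. (2007). Weak convergence of measure-valued processes and $r$-point functions. *Ann. Probab.* **35** 1769–1782.

[17] JANSSEN, H. K. (1981). On the nonequilibrium phase transition in reaction-diffusion systems with an absorbing stationary state. *Z. Phys. B* **42**.

[18] KOZMA, G. and NACHMIAS, A. (2009). The Alexander–Orbach conjecture holds in high dimensions. *Invent. Math.* **178**.

[19] PERKINS, E. (2002). Dawson–Watanabe superprocesses and measure-valued diffusions. *Lecture Notes in Math.* **1781**. Springer, Berlin.
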